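\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\M}{{\mathbf M}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\operatorname{SL}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The least area bounded by twice a curve]{Vortex densities and the least area bounded by twice a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the least area bounded by a closed curve in Euclidean space with the least area bounded by the same curve traversed twice. L.~C.~Young found in 1963 that the second can be less than twice the first. In our main result, we show that it can be an arbitrarily small fraction of the first: for large $N$ there is a smooth simple closed curve in $\R^N$ for which the ratio is $O(1/\log\log N)$. This answers a question of Morgan and White, and shows that the constant in R.~Young's nonorientability theorem must depend on the ambient dimension. The curves are drawn on large nonorientable surfaces on which a vortex density model, of the kind studied by Baldo, Jerrard, Orlandi and Soner, has a critical field bounded away from zero.
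\end{abstract}

\maketitle

\section{Introduction}

In this paper we ask how the solution of Plateau's problem changes when the boundary is given a multiplicity. For a closed oriented curve $\Gamma$ in $\R^N$ and an integer $k\ge1$, let $\calA(k\Gamma)$ be the least area of an oriented surface, that is, an integral current, with boundary $k\Gamma$. Clearly $\calA(k\Gamma)\le k\calA(\Gamma)$.

In $\R^3$ equality holds, by a theorem of Federer \cite{F2}. In $\R^4$ it can fail, as shown by L.~C.~Young \cite{LCY} for $k=2$ and by Morgan \cite{Mo} and White \cite{Wh} for higher multiples. These examples led to the question whether a multiple of a boundary can be spanned by \emph{less} area than the boundary itself; see \cite{Mo,Wh}, \cite[Problem 1.13]{Br}, and the account in \cite{Liu}. The analogous question for homology classes, where one is free to choose a Riemannian metric, was answered by Liu \cite{Liu}.

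Here we answer the question in Euclidean space, already for curves and $k=2$. If the dimension is large, then $\calA(2\Gamma)/\calA(\Gamma)$ can be as small as we please.

Our lower bound for $\calA(\Gamma)$ can be phrased in terms of the vortex densities studied by Baldo, Jerrard, Orlandi and Soner \cite{BJOS}. They minimize the mass of the vorticity plus a quadratic term. By convex duality, they show that the minimizer is free of vortices exactly when the applied field has a potential obeying a pointwise bound, and that this bound is saturated along any vortex lines that do occur. Such a potential also gives a lower bound for the length of the vortex lines of any other configuration. No single potential can solve our problem, because a linear test cannot distinguish $2\Gamma$ from two copies of $\Gamma$. We therefore choose a different applied field for each competing surface and for each distance from $\Gamma$. This requires surfaces on which \emph{every} field below a fixed strength is subcritical, and most of the paper is devoted to constructing them and placing them in $\R^N$.

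\subsection{the Plateau problem with multiplicity}

For a compactly supported integral cycle $T$ in $\R^N$, let $\calA(T)$ be the least mass of an integral current with boundary $T$. Let $\calA_2(T)$ be the least mass of a flat chain modulo $2$ with boundary $T$ modulo $2$. The second problem admits nonorientable competitors, and
\begin{equation}\label{odd}
\calA_2(T)\le \calA(kT)\qquad\text{for every odd }k.
\end{equation}
Our main result is the following.

\begin{theorem}\label{T.main}
There are absolute constants $c>0$ and $N_0$ such that for every $N\ge N_0$ there is a smooth simple closed curve $\Gamma\subset\R^N$ with
\begin{equation}\label{main}
\calA(\Gamma)\ \ge\ \calA_2(\Gamma)\ \ge\ c\,(\log\log N)\,\calA(2\Gamma).
\end{equation}
In particular, $\calA(2\Gamma)<\calA(\Gamma)$ when $N$ is large.
\end{theorem}

The same holds for boundaries of any dimension.

\begin{corollary}\label{C.dim}
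For every $d\ge1$ there is $c_d>0$ such that, for all large $N$, some smooth closed connected oriented $d$-dimensional submanifold $\Gamma\subset\R^N$ satisfies \eqref{main} with $c_d$ in place of $c$.
\end{corollary}

\begin{remark}
The ambient dimension has to grow if the ratio is to be unbounded. Indeed, R.~Young \cite{RY} proved that $\calA(T)\le C(d,N,k)\,\calA(kT)$ for $d$-cycles in $\R^N$. Theorem~\ref{T.main} shows that his constant is at least $c\log\log N$ when $d=1$ and $k=2$.
\end{remark}

\begin{remark}
If $\alpha$ is a $1$-form and $d\alpha$ has comass at most $1$, then $\int_\Gamma\alpha\le\frac12\calA(2\Gamma)$. So for the curves of Theorem~\ref{T.main}, calibrations detect only a vanishing fraction of the least area. Also, by \eqref{odd}, every odd multiple of $\Gamma$ is much more expensive to span than $2\Gamma$.
\end{remark}

\subsection{a vortex density functional}\label{S.model}

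Let $\Sigma$ be the closed nonorientable surface with one vertex, four edges and one octagonal face that is given by the presentation
\begin{equation}\label{G}
G=\langle a_1,a_2,a_3,a_4\ |\ a_1^2a_2^2a_3^2a_4^2\rangle .
\end{equation}
Let $Z$ be a connected cover of $\Sigma$ of finite degree $|Z|$, with the cells and their orientations lifted from $\Sigma$. It has $|Z|$ vertices, $4|Z|$ edges and $|Z|$ faces. Each edge $e$ occurs exactly twice in the boundaries of the faces, both times with positive sign. If $f_e,f_e'$ are the faces concerned, then the boundary of a $2$-chain $v$ is
\begin{equation}\label{bdry}
\partial v(e)=v(f_e)+v(f'_e).
\end{equation}
In particular the sum $\tau_Z$ of all the edges is a cycle, and $2\tau_Z$ is the boundary of the sum of all the faces.

For real functions $v$ and $\Phi$ on the faces we define
\begin{equation}\label{calG}
\calG(v):=\sum_e|\partial v(e)|+\frac12\sum_f|v(f)-\Phi(f)|^2 .
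\end{equation}
This is a discrete version of the functionals of \cite{BJOS} and of the model of Rudin, Osher and Fatemi \cite{ROF}. We regard $\partial v$ as a density of vortex lines and $\Phi$ as the applied field. The associated nonlocal norm is
\begin{equation}\label{star}
\|\Phi\|_*:=\inf\{\|\alpha\|_\infty\ :\ \partial^*\alpha=\Phi\},
\end{equation}
where $\alpha$ ranges over real functions on the edges and $\partial^*$ is the adjoint of $\partial$.

We deduce Theorem~\ref{T.main} from the next result. In it, $X^0$ is the set of vertices of $X$, and $d_X$ is the distance along edges.

\begin{theorem}\label{T.surf}
There are absolute constants $h,\Lambda,C>0$ such that for every large integer $\ell$ there is a finite connected cover $X$ of $\Sigma$ with the following properties.

\smallskip\noindent
{\bf 1}. Every closed edge path of length at most $\ell$ is contractible in $X$.

\smallskip\noindent
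{\bf 2}. If $\|\Phi\|_\infty\le h$, then the minimizer of $\calG$ on $X$ is $v_0=0$. Equivalently,
\begin{equation}\label{meissner}
\|\Phi\|_*\le h^{-1}\|\Phi\|_\infty\qquad\text{for all }\Phi .
\end{equation}

\smallskip\noindent
{\bf 3}. For some $N\le e^{C\ell^2}$ there is an injective map $F:X^0\to\R^N$ such that $|F(x)-F(x')|\le1$ for adjacent $x,x'$, and
\begin{equation}\label{embed}
\min\{d_X(x,x'),\ell\}\le\Lambda\big(1+|F(x)-F(x')|^2\big)\qquad\text{for all }x,x'\in X^0 .
\end{equation}
\end{theorem}

The curve $\Gamma$ will be a smoothing of $F(\tau_X)$, so that $2\Gamma$ bounds a surface of area $O(|X|)$. In outline, the lower bound goes as follows. Slice a surface spanning $\Gamma$ at distance $r$ from $F(X^0)$, where $1<r<c\sqrt\ell$. By {\bf 1} and {\bf 3}, the slice can be carried back to a cycle in $X$ homologous to $\tau_X$, and its length is multiplied by at most $Cr$. By {\bf 2}, every such cycle has length at least $c|X|$. Hence the area is at least $c|X|\int dr/r$, which is of order $|X|\log\ell$.

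\begin{remark}
Conditions {\bf 2} and {\bf 3} compete with each other. The obvious way to obtain {\bf 2} is to use an expander, but a $1$-Lipschitz map from an expander to a Hilbert space keeps most pairs of points at bounded distance. We take $X$ to be an abelian cover of an expander, with a deck group of \emph{odd} exponent. Passing to the cover makes {\bf 3} possible, and oddness preserves {\bf 2}.
\end{remark}

\subsection{previous work}

L.~C.~Young's curve lies on a Klein bottle in $\R^4$. In the description given in \cite{RY}, the ratio $\calA(2\Gamma)/\calA(\Gamma)$ is about $3/2$. We know of no earlier Euclidean example with $\calA(kT)<\calA(T)$, for any $k$ or in any dimension. Liu \cite{Liu} obtains arbitrarily small ratios for suitable multiples of a homology class, by constructing metrics in which leaving a neighborhood of a given submanifold is expensive. These examples do not transfer to $\R^N$ by isometric embedding, since competitors may then leave the manifold.

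R.~Young \cite{RY} observes that, by Cheeger's inequality, expanding surfaces are hard to cut into orientable pieces. He suggests that such behavior may be absent from surfaces that embed in $\R^N$ in a bi-Lipschitz way. Our surfaces are hard to cut for the same reason, and the much weaker embedding \eqref{embed} turns out to be just enough.

Two other ingredients have precedents. The primal form of \eqref{meissner} is the inequality $\|\partial v\|_1\ge h\|v\|_1$. That a spectral gap implies it is also known as the easy half of the Cheeger inequality of \cite{DR,Tr}. Homology covers of \emph{graphs} were embedded in Hilbert space by Arzhantseva, Guentner and \v Spakula \cite{AGS} and by Khukhro \cite{Kh}. Their coordinates are indexed by single edges, which do not define cocycles on a surface. We use long closed walks instead, and estimate them through a magnetic Laplacian. This is in the spirit of the correspondence between locally testable codes and $\ell^1$ embeddings in \cite{GVZ}.

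\section{background and notation}

The letters $c,C$ denote positive absolute constants that may change from line to line.

\subsection{chains}\label{S.chains}

We identify cellular chains with functions on cells. The norms $\|\cdot\|_p$ and the inner product $\langle\cdot,\cdot\rangle$ refer to counting measure, and $v^{\rm av}$ is the average of $v$. For a chain $z$ with coefficients in $\F_2$ or $\F_3$, we write $|z|$ for the number of cells in its support.

For currents and flat chains modulo $2$ we refer to \cite{F1,Fl}. Mass is denoted by $\M$. If $T$ is a polyhedral $1$-cycle, then $\calA_2(T)$ is the infimum of $\M(I)$ over \emph{polyhedral} chains modulo $2$ with $\partial I=T$. Indeed, any competitor $I$ is a flat limit of polyhedral chains $I_j$ with $\M(I_j)\to\M(I)$. Then $\partial I_j-T=P_j+\partial Q_j$ with $P_j,Q_j$ polyhedral and of vanishing mass. The cycle $P_j$ is filled, with area at most $\M(P_j)^2$, by taking a cone over each of its components.

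\subsection{quoted results}\label{S.quoted}

We will use the following four facts.

\smallskip\noindent
{\bf (a)} (Baumslag \cite{Ba}.) Let $G_0$ be a free group, let $\bar G_0$ be a second copy of it, and let $w\in G_0$ be nontrivial and not a proper power. Let $\pi_j:G_0*_{w=\bar w}\bar G_0\to G_0$ be the homomorphism with $\pi_j(g)=g$ and $\pi_j(\bar g)=w^jgw^{-j}$ for $g\in G_0$. Then every nontrivial element has a nontrivial image under $\pi_j$ for some $j\ge1$.

\smallskip\noindent
{\bf (b)} (Bourgain and Gamburd \cite[Theorem 1]{BG}.) Suppose that $g_1,g_2\in\SL_2(\Z)$ generate a nonabelian free group. Then there is $\lambda_0>0$ such that, for all large primes $p$, they generate $Q=\SL_2(\F_p)$ and
\[
\sum_{q\in Q}\sum_{i=1,2}|v(q)-v(qg_i)|^2\ge\lambda_0\|v-v^{\rm av}\|_2^2\qquad\text{for all }v:Q\to\R .
\]

\smallskip\noindent
{\bf (c)} (Johnson and Lindenstrauss \cite{JL}.) Any set of $k\ge2$ points in a Hilbert space can be mapped to $\R^N$, for some $N\le C\log k$, so that each distance is multiplied by a factor in $[\frac14,\frac12]$.

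\smallskip\noindent
{\bf (d)} (Takagi factorization, see \cite[Corollary 4.4.4]{HJ}.) If $K$ is a complex matrix with $K^T=K$ and largest singular value $s_1$, then $\psi^TK\psi=s_1$ for some unit vector $\psi$.

\subsection{duality}

The next lemma is the finite-dimensional form of the duality in \cite{BJOS}, whose use for vortex problems goes back to \cite{BS}.

\begin{lemma}\label{L.dual}
The functional $\calG$ has a unique minimizer. A function $v_0$ is this minimizer if and only if there is a function $\alpha$ on the edges such that
\begin{equation}\label{dual}
\Phi-v_0=\partial^*\alpha,\qquad\|\alpha\|_\infty\le1,\qquad\alpha(e)\,\partial v_0(e)=|\partial v_0(e)|\ \text{ for all }e.
\end{equation}
In particular, $v_0=0$ if and only if $\|\Phi\|_*\le1$.
\end{lemma}

\begin{proof}
The functional is strictly convex and coercive. The last two conditions in \eqref{dual} say that $\alpha$ is a subgradient of $\|\cdot\|_1$ at $\partial v_0$. So \eqref{dual} says that $0$ is a subgradient of $\calG$ at $v_0$. For the final claim, note that the infimum in \eqref{star} is attained when it is finite.
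\end{proof}

\section{vortex density on nonorientable surfaces}

In this section we prove Theorem~\ref{T.surf}. Let $\omega=e^{2\pi i/3}$, and define $\Theta:\C\to\C$ by $\Theta(re^{i\theta})=re^{3i\theta}$. This map is $3$-Lipschitz, and
\begin{equation}\label{Theta}
|\Theta(\zeta)|=|\zeta|,\qquad\Theta(\omega\zeta)=\Theta(\zeta),\qquad\Theta(-\zeta)=-\Theta(\zeta),\qquad\Theta(\bar\zeta)=\overline{\Theta(\zeta)}.
\end{equation}

\subsection{an expanding surface}

\begin{lemma}\label{L.base}
There is an absolute constant $\lambda\in(0,1]$ such that for every large $\ell$ there is a connected regular cover $Y$ of $\Sigma$, of degree $n$ with $e^{\ell^2}\le n\le e^{C\ell^2}$, with the following properties. Every closed edge path of length at most $\ell$ is contractible, $f_e\ne f_e'$ for every edge $e$, and for every complex function $v$ on the faces,
\begin{align}
\sum_e|v(f_e)-v(f_e')|^2&\ge\lambda\|v-v^{\rm av}\|_2^2,\label{gapminus}\\
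\sum_e|v(f_e)+v(f_e')|^2&\ge\lambda\|v\|_2^2 .\label{gapplus}
\end{align}
\end{lemma}

\begin{proof}
{\bf Step 1}. We first find a finite quotient of $G$. The relation in \eqref{G} reads $a_1^2a_2^2=a_4^{-2}a_3^{-2}$. So $G$ has the form in {\bf (a)}, with $G_0=\langle a_1,a_2\rangle$, $w=a_1^2a_2^2$, $\bar a_1=a_4^{-1}$ and $\bar a_2=a_3^{-1}$. Let
\[
M_1=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad M_2=\begin{pmatrix}1&0\\2&1\end{pmatrix},\qquad W=M_1^2M_2^2=\begin{pmatrix}17&4\\4&1\end{pmatrix}.
\]
It is classical that $M_1,M_2$ freely generate a free group. Put $W_t=W+t\,\mathrm{Id}$ and $D(t)=\det W_t=t^2+18t+1$. Since $W_t$ commutes with $W$, whenever $D(t)\ne0$ there is a homomorphism $\phi_t:G\to\SL_2(\R)$ with
\[
a_1\mapsto M_1,\qquad a_2\mapsto M_2,\qquad a_3\mapsto W_tM_2^{-1}W_t^{-1},\qquad a_4\mapsto W_tM_1^{-1}W_t^{-1}.
\]
For $j\ge1$ the matrix $W^j$ is not scalar, so by the Cayley--Hamilton theorem it is a nonzero multiple of some $W_t$. Thus each $\pi_j$ is one of the $\phi_t$.

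If $g\ne1$ has word length at most $\ell$, then $P_g(t):=D(t)^\ell(\phi_t(g)-\mathrm{Id})$ is a matrix of integer polynomials of degree at most $2\ell$. By {\bf (a)} it does not vanish identically. There are at most $9^\ell$ such $g$, so we can fix an integer $1\le t\le3\ell\,9^\ell$ with $P_g(t)\ne0$ for all of them. The number $D(t)$ and the entries of these matrices are bounded by $(Ct^2)^\ell\le e^{C_1\ell^2}$, where $C_1\ge1$ is absolute. Choose a prime $p$ with $e^{C_1\ell^2}<p\le2e^{C_1\ell^2}$. Then $\phi_t$ reduces modulo $p$ to a homomorphism $G\to Q=\SL_2(\F_p)$ whose kernel contains no nontrivial element of length at most $\ell$. It is onto, because $M_1,M_2$ generate $Q$.

Let $Y$ be the corresponding cover, so that $n=|Q|=p(p^2-1)$. A closed edge path of length at most $\ell$ spells a word that is trivial in $Q$, and hence in $G$. It is therefore contractible.

{\bf Step 2}. The vertices of $Y$ are the elements of $Q$. We label each face by the vertex at which its boundary word begins. Let $u_i=a_1^2\cdots a_{i-1}^2$ and $b_i=u_ia_iu_i^{-1}$. The edge labelled $a_i$ that starts at $qu_ia_i$ belongs to the faces $q$ and $qb_i$. These are distinct, since $a_i\ne1$ in $Q$. For either choice of sign it follows that
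\[
\sum_e|v(f_e)\pm v(f_e')|^2=\sum_{q}\sum_{i=1}^4|v(q)\pm v(qb_i)|^2\ge\frac14\sum_q\sum_{i=1,2}|v(q)-v(qb_i^2)|^2 .
\]
The elements $b_1^2,b_2^2$ are the reductions of $M_1^2$ and $M_1^2M_2^2M_1^{-2}$. These two matrices generate a nonabelian free group and do not depend on $\ell$. By {\bf (b)}, the right-hand side is at least $\lambda\|v-v^{\rm av}\|_2^2$ with $\lambda=\min\{\lambda_0/4,1\}$. This proves \eqref{gapminus}, and it proves \eqref{gapplus} when $v^{\rm av}=0$. The general case of \eqref{gapplus} follows from the identity $\|\partial v\|_2^2=\|\partial(v-v^{\rm av})\|_2^2+16n|v^{\rm av}|^2$.
\end{proof}

From now on $X$ is the cover of $Y$ corresponding to the kernel of
\[
\pi_1(Y)\to H:=H_1(Y;\F_3).
\]
Its deck group is $H$, and $|X|\le n\,3^{4n}$. Contractible loops lift to contractible loops, so $X$ satisfies assertion {\bf 1} of Theorem~\ref{T.surf}.

\subsection{the critical applied field}

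\begin{proof}[Proof of Theorem~\ref{T.surf}, assertion {\bf 2}]
{\bf Step 1}. We claim that every complex function $v$ on the faces of $X$ satisfies
\begin{equation}\label{gapX}
\|\partial v\|_2^2\ge\frac\lambda9\|v\|_2^2 .
\end{equation}
The abelian group $H$ acts unitarily on chains and commutes with $\partial$. So we may assume that $v$ transforms under $H$ by a single character. The values of this character are cube roots of unity. By \eqref{Theta}, $\Theta\circ v$ is then invariant under $H$, and hence is lifted from $Y$. Since $\Theta$ is odd and $3$-Lipschitz, $|\partial(\Theta\circ v)|\le3|\partial v|$ on every edge. Now \eqref{gapplus} gives
\[
9\|\partial v\|_2^2\ge\|\partial(\Theta\circ v)\|_2^2\ge\lambda\|\Theta\circ v\|_2^2=\lambda\|v\|_2^2 .
\]

{\bf Step 2}. Let $h=\lambda/18$ and $\|\Phi\|_\infty\le h$. Take $v_0,\alpha$ as in \eqref{dual}, and put $\sigma=\sign v_0$, with $\sign0=0$. If $\partial\sigma(e)\ne0$, then $\partial v_0(e)$ is nonzero and has the same sign as $\partial\sigma(e)$. Thus the constraint on $\alpha$ is saturated along $\partial\sigma$, which is a contact curve in the language of \cite{BJOS}. Consequently
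\[
\|\partial\sigma\|_1=\langle\alpha,\partial\sigma\rangle=\langle\Phi-v_0,\sigma\rangle\le h\|\sigma\|_1-\|v_0\|_1 .
\]
On the other hand $|\partial\sigma|\le2$, so \eqref{gapX} gives
\[
\|\partial\sigma\|_1\ge\tfrac12\|\partial\sigma\|_2^2\ge h\|\sigma\|_2^2=h\|\sigma\|_1 .
\]
Hence $v_0=0$. The equivalence with \eqref{meissner} follows from Lemma~\ref{L.dual} and homogeneity.
\end{proof}

\subsection{a magnetic Laplacian}

We regard a $1$-chain $A$ on $Y$ with coefficients in $\F_3$ as a magnetic potential, and the addition of a boundary as a change of gauge. Set
\[
[A]:=\min\{|A+\partial u|\ :\ u\text{ is a $2$-chain on $Y$ with coefficients in }\F_3\}.
\]
Let $K_A$ be the complex symmetric matrix, indexed by the faces of $Y$, with entries
\[
K_A(f,f'):=\frac18\sum_{e\,:\,\{f_e,f_e'\}=\{f,f'\}}\omega^{A(e)} ,
\]
and let $s_1(A)\ge\dots\ge s_n(A)$ be its singular values. It is essential that the following bound is linear in $[A]$.

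\begin{lemma}\label{L.mag}
With $\kappa=\lambda/1160$, we have $s_1(A)\le1-\kappa[A]/n$ for every $A$.
\end{lemma}

\begin{proof}
By {\bf (d)} there is $\psi$ with $\|\psi\|_2^2=n$ and $\psi^TK_A\psi=ns_1(A)$. Every face has eight edges, so
\[
E:=\sum_e\big|\omega^{A(e)}\psi(f_e)-\overline{\psi(f_e')}\big|^2=8n(1-s_1(A)).
\]
Write $\Psi:=\Theta\circ\psi=\Psi_1+i\Psi_2$ with $\Psi_1,\Psi_2$ real, and let $\mu=\Psi_1^{\rm av}$. We have $\|\Psi\|_2^2=n$. Replacing $\psi$ by $-\psi$ if necessary, we may assume that $0\le\mu\le1$. By \eqref{Theta},
\begin{align*}
9E&\ge\sum_e\big|\Psi(f_e)-\overline{\Psi(f_e')}\big|^2\\
&=\sum_e|\Psi_1(f_e)-\Psi_1(f_e')|^2+\sum_e|\Psi_2(f_e)+\Psi_2(f_e')|^2 .
\end{align*}
By \eqref{gapminus} and \eqref{gapplus}, this is at least $\lambda\|\Psi-\mu\|_2^2=\lambda n(1-\mu^2)$. Hence
\[
\|\Psi-1\|_2^2=2n(1-\mu)\le18E/\lambda .
\]

For each face $f$, write $\psi(f)=r\omega^{u(f)}e^{i\theta}$ with $r\ge0$, $u(f)\in\F_3$ and $|\theta|\le\pi/3$. Then
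\[
|\psi(f)-\omega^{u(f)}|=|re^{i\theta}-1|\le|re^{3i\theta}-1|=|\Psi(f)-1| .
\]
For every edge it follows that
\begin{align*}
\big|\omega^{A(e)+\partial u(e)}-1\big|&=\big|\omega^{A(e)}\omega^{u(f_e)}-\overline{\omega^{u(f_e')}}\big|\\
&\le\big|\omega^{A(e)}\psi(f_e)-\overline{\psi(f_e')}\big|+|\Psi(f_e)-1|+|\Psi(f_e')-1| .
\end{align*}
We square and sum over $e$, using $|\omega-1|^2=3$. This yields
\[
[A]\le|A+\partial u|\le E+8\|\Psi-1\|_2^2\le\frac{145}{\lambda}E=\frac n\kappa(1-s_1(A)).\qedhere
\]
\end{proof}

\subsection{the map into Euclidean space}

\begin{proof}[Proof of Theorem~\ref{T.surf}, assertion {\bf 3}]
For $x,x'\in X^0$, project an edge path from $x$ to $x'$ down to $Y$, and let $A_{xx'}$ be the resulting chain with coefficients in $\F_3$. By the definition of $X$, this chain does not depend on the path, up to boundaries.

{\bf Step 1}. We claim that
\begin{equation}\label{dist}
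\min\{d_X(x,x'),\ell\}\le\min\{[A_{xx'}],\ell\}.
\end{equation}
We may assume that $[A_{xx'}]\le\ell$. Let $A=A_{xx'}+\partial u$ attain the minimum in the definition of $[A_{xx'}]$, and let $y,y'$ be the projections of $x,x'$. Then $\partial A=y'-y$. The coefficients of $\partial A$ sum to zero on each component of the support of $A$. So this support contains a simple path $\beta$ from $y$ to $y'$, where we take $\beta$ to be constant if $y=y'$. The cycle $A-\beta$ is supported on at most $\ell$ edges. It is thus a combination of simple closed paths of length at most $\ell$, and so it is a boundary. Therefore $A_{xx'}-\beta$ is a boundary, which means that the lift of $\beta$ starting at $x$ ends at $x'$. This gives $d_X(x,x')\le|A|$, proving \eqref{dist}.

{\bf Step 2}. A \emph{closed walk} of length $2k$ is a sequence $\gamma=(f_0,e_1,f_1,\dots,e_{2k},f_{2k})$ of faces and edges of $Y$, where $f_{2k}=f_0$ and $f_{j-1},f_j$ are the two faces of $e_j$. Define
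\[
z_\gamma(A):=\sum_{j=1}^{2k}(-1)^{j-1}A(e_j)\in\F_3 .
\]
By \eqref{bdry}, this sum telescopes to zero when $A$ is a boundary. Since $K_A^*=\overline{K_A}$, expanding the trace gives
\begin{equation}\label{trace}
\sum_{j=1}^ns_j(A)^{2k}=\tr\big((K_A\overline{K_A})^k\big)=8^{-2k}\sum_{\gamma\text{ of length }2k}\omega^{z_\gamma(A)} .
\end{equation}
In particular the left-hand side is largest when $A=0$.

The matrix $K_0$ fixes the constants, and $8\langle(\mathrm{Id}\pm K_0)v,v\rangle=\sum_e|v(f_e)\pm v(f_e')|^2$. By Lemma~\ref{L.base}, its other $n-1$ eigenvalues have modulus at most $1-\lambda/8$. So if $m=\lceil8\lambda^{-1}\log n\rceil$, then
\[
\sum_js_j(A)^{2m}\le\sum_js_j(0)^{2m}\le1+\frac1n .
\]
Put $\varphi(A):=\sum_js_j(A)^{4m}$. Using Lemma~\ref{L.mag}, we conclude that
\begin{equation}\label{phi}
1\le\varphi(0)\le2,\qquad\varphi(A)\le s_1(A)^{2m}\Big(1+\frac1n\Big)\le e^{-2m\kappa[A]/n}+\frac1n .
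\end{equation}

{\bf Step 3}. Fix $x_0\in X^0$, and define a complex vector, indexed by the closed walks of length $4m$, by
\[
F_0(x):=\sqrt{\frac n{24m}}\ 8^{-2m}\,\big(\omega^{z_\gamma(A_{x_0x})}\big)_\gamma .
\]
We have $z_\gamma(A_{x_0x'})-z_\gamma(A_{x_0x})=z_\gamma(A_{xx'})$, so \eqref{trace} gives
\begin{equation}\label{F0}
|F_0(x)-F_0(x')|^2=\frac n{12m}\big(\varphi(0)-\varphi(A_{xx'})\big).
\end{equation}

For an edge $e$ of $Y$, let $\nu(e)$ be $8^{-4m}$ times the number of closed walks of length $4m$ that use $e$. Then $\sum_e\nu(e)\le4m\varphi(0)\le8m$. The deck group of $Y\to\Sigma$ preserves $\nu$, and each of its orbits consists of $n$ edges. Hence $\nu(e)\le8m/n$. If $x,x'$ are adjacent, we may take $A_{xx'}=\pm e$ for some $e$, and then \eqref{trace} gives
\[
\varphi(0)-\varphi(A_{xx'})\le\tfrac32\nu(e)\le12m/n .
\]
Thus $|F_0(x)-F_0(x')|\le1$ for adjacent vertices.

For arbitrary $x,x'$ we combine \eqref{phi}, \eqref{F0} and the inequality $1-e^{-s}\ge\frac12\min\{s,1\}$ to obtain
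\[
|F_0(x)-F_0(x')|^2\ge\frac1{24}\min\Big\{2\kappa[A_{xx'}],\frac nm\Big\}-1 .
\]
For large $\ell$ we have $n/m\ge\ell$, since $n\ge e^{\ell^2}$. So \eqref{dist} implies
\begin{equation}\label{F0low}
|F_0(x)-F_0(x')|^2\ge\frac\kappa{12}\min\{d_X(x,x'),\ell\}-1 .
\end{equation}

{\bf Step 4}. Apply {\bf (c)} to the set $F_0(X^0)$. This gives a map into $\R^N$ with $N\le C\log|X|\le e^{C\ell^2}$. Move each image point by less than $\frac14$ to obtain an injective map $F$. Then adjacent vertices have images at distance at most $1$, and
\[
|F_0(x)-F_0(x')|\le4|F(x)-F(x')|+2\qquad\text{for all }x,x'.
\]
Together with \eqref{F0low}, this proves \eqref{embed}.
\end{proof}

\section{least area in Euclidean space}

\subsection{polygons}

Let $X$ and $F$ be as in Theorem~\ref{T.surf}. Let $T$ be the sum, over all edges of $X$, of the oriented segment from the image of the initial vertex to the image of the final vertex. This is an integral polyhedral $1$-cycle in $\R^N$.

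\begin{proposition}\label{P.poly}
There is an integral polyhedral chain $S$ with $\partial S=2T$ and $\M(S)\le16|X|$. If $\ell$ is large, then
\begin{equation}\label{lower}
\calA_2(T)\ge c\,|X|\log\ell .
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1}. The boundary of a face is mapped to a closed polygon with eight sides, each of length at most $1$. The cone over this polygon from one of its vertices has area at most $16$. Let $S$ be the sum of these cones. Then $\partial S=2T$ by \eqref{bdry}.

{\bf Step 2}. In the rest of the proof, homology is taken modulo $2$. We claim that every cellular cycle $z$ homologous to $\tau_X$ satisfies
\begin{equation}\label{long}
|z|\ge\frac h2|X| .
\end{equation}
Write $z=\tau_X+\partial u$, and take as applied field the real function $\Phi=(-1)^u$. By \eqref{bdry}, $\partial\Phi=\pm2$ on the support of $z$, and $\partial\Phi=0$ elsewhere. By \eqref{meissner} there is a potential $\alpha$ with $\partial^*\alpha=\Phi$ and $\|\alpha\|_\infty\le1/h$. Hence
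\[
|X|=\langle\Phi,\Phi\rangle=\langle\alpha,\partial\Phi\rangle\le\frac2h|z| .
\]

{\bf Step 3}. We next carry cycles in $\R^N$ back to $X$. Let $R=\sqrt{\ell/(30\Lambda)}$, which we may assume exceeds $2$, and let
\[
U:=\{y\in\R^N:\dist(y,F(X^0))<R\}.
\]
For each $y\in U$ choose a vertex $\xi(y)$ whose image under $F$ is nearest to $y$. Note that $\xi(F(x))=x$. If $y,y'\in U$ and $|y-y'|\le R$, then $|F(\xi(y))-F(\xi(y'))|\le3R$. Since $\Lambda(1+9R^2)\le\ell/3$, it follows from \eqref{embed} that
\begin{equation}\label{third}
d_X(\xi(y),\xi(y'))\le\ell/3 .
\end{equation}

Call a singular simplex in $U$ \emph{small} if its image has diameter at most $R$. By barycentric subdivision, small simplices compute the homology of $U$. To a small $1$-simplex with endpoints $y,y'$ we assign a shortest edge path from $\xi(y)$ to $\xi(y')$. Extended linearly, this assignment sends cycles to cycles. By \eqref{third} it sends the boundary of a small $2$-simplex to a closed path of length at most $\ell$, which is contractible. It therefore induces a homomorphism
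\[
\xi_*:H_1(U;\F_2)\to H_1(X;\F_2).
\]
Each segment of $T$ is small. It is sent to a path that forms, with the corresponding edge of $X$, a loop of length at most $2$. So $\xi_*$ sends the class of $T$ to the class of $\tau_X$.

{\bf Step 4}. Let $I$ be a polyhedral chain modulo $2$ with $\partial I=T$. In order to keep its slices polyhedral, we fix a norm $\|\cdot\|$ on $\R^N$ whose unit ball is a polytope and which satisfies $\frac12|y|\le\|y\|\le|y|$. The function
\[
\varrho(y):=\min_{x\in X^0}\|y-F(x)\|
\]
is piecewise affine and $1$-Lipschitz, and $\varrho\le\frac12$ on the support of $T$. For almost every $r\in(1,R/2)$, the restriction of $I$ to $\{\varrho<r\}$ has boundary $T+T_r$, where $T_r$ is a polyhedral cycle modulo $2$ in $\{\varrho=r\}$. By the coarea inequality,
\begin{equation}\label{coarea}
\M(I)\ge\int_1^{R/2}\M(T_r)\,dr .
\end{equation}
The set $\{\varrho\le r\}$ lies within distance $2r$ of $F(X^0)$, and hence in $U$. So $T_r$ is homologous to $T$ in $U$.

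The cycle $T_r$ is a finite graph with even degrees. It is therefore a sum of closed polygons whose lengths add up to $\M(T_r)$. Cut a polygon of length $L$ into $\lceil L/r\rceil$ arcs of length at most $r$, regard these as small simplices, and apply the assignment of Step 3. If $L\le r$, there is one arc, its endpoints coincide, and it is sent to a constant path. If $L>r$, there are at most $2L/r$ arcs. The endpoints $y,y'$ of each satisfy $|F(\xi(y))-F(\xi(y'))|\le5r$. By \eqref{embed} and \eqref{third}, the arc is then sent to a path of length at most $26\Lambda r^2$.

In this way we obtain a cycle $z$ homologous to $\tau_X$ with $|z|\le52\Lambda r\,\M(T_r)$. Comparing with \eqref{long}, we find that
\[
\M(T_r)\ge\frac{h|X|}{104\Lambda\,r}\qquad\text{for almost every }r\in(1,R/2).
\]
Now \eqref{coarea} gives $\M(I)\ge\frac h{104\Lambda}|X|\log(R/2)$. By Section~\ref{S.chains} and the choice of $R$, this proves \eqref{lower}.
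\end{proof}

\subsection{smooth boundaries}

\begin{proof}[Proof of Theorem~\ref{T.main}]
Given a large $N$, let $\ell$ be the largest integer with $e^{C\ell^2}\le N$, where $C$ is the constant of Theorem~\ref{T.surf}. Then $\log\ell\ge\frac13\log\log N$, and we may regard $F$ as a map into $\R^N$.

The edges of $X$ form a connected directed graph in which four edges enter and four edges leave each vertex. This graph has an Euler circuit, so $T$ is the current of a single closed polygonal path. Since $N\ge3$, mollification followed by a generic perturbation approximates this path uniformly by smooth simple closed curves of bounded length. The areas of the linear homotopies tend to zero, so one of these curves $\Gamma$ satisfies $\calA(\Gamma-T)\le1$. By Proposition~\ref{P.poly},
\[
\calA(2\Gamma)\le16|X|+2,\qquad\calA_2(\Gamma)\ge c|X|\log\ell-1 .
\]
These estimates and \eqref{odd} give \eqref{main}.
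\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.dim}]
Let $d\ge2$, and let $\Gamma_1\subset\R^{N-d}$ be a curve given by Theorem~\ref{T.main}. Choose $L$ with $L^2\ge\calA_2(\Gamma_1)$, and let $\Gamma$ be the product of $\Gamma_1$ with the sphere of radius $L$ about the origin in $\R^d$. Taking the product of a filling of $2\Gamma_1$ with this sphere, we see that $\calA(2\Gamma)\le C_dL^{d-1}\calA(2\Gamma_1)$.

Let $I$ be a flat chain modulo $2$, of finite mass, with boundary $\Gamma$. Slice it by the projection onto the last $d-1$ coordinates. For almost every $\eta\in\R^{d-1}$ with $|\eta|<L/2$, the slice $I_\eta$ is a $2$-chain in $\R^{N-d}\times\R$ with boundary $\Gamma_1\times\{-b,b\}$, where $b\ge L/2$. At some height in $(-b,b)$, the chain $I_\eta$ has a slice of mass at most $\M(I_\eta)/L$. Project the part of $I_\eta$ above this height to $\R^{N-d}$, and fill the projected slice using the isoperimetric inequality. This shows that
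\[
\calA_2(\Gamma_1)\le\M(I_\eta)+L^{-2}\M(I_\eta)^2 .
\]
By the choice of $L$, it follows that $\M(I_\eta)\ge\frac12\calA_2(\Gamma_1)$. Since $\M(I)\ge\int\M(I_\eta)\,d\eta$, we obtain $\calA_2(\Gamma)\ge c_dL^{d-1}\calA_2(\Gamma_1)$, and the conclusion follows.
\end{proof}

\section{further remarks}

\subsection{quantitative nonorientability}

The main theorem of \cite{RY} states that every $d$-cycle modulo $2$ in $\R^N$ is congruent to an integral cycle whose mass is larger by at most a factor $C(d,N)$. For $d=2$ this factor must be at least $c\log\log N$. Indeed, the chain $S$ of Proposition~\ref{P.poly} is a cycle modulo $2$. If $S-2I$ is an integral cycle, then $\partial I=T$, and so for large $\ell$
\[
\M(S-2I)\ge2\calA(T)-\M(S)\ge c\,(\log\ell)\,\M(S).
\]
In infinite dimensions even the qualitative statement fails. Here currents are understood in the sense of \cite{AK}.

\begin{corollary}
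In the Hilbert space $\ell^2$ there is an integer rectifiable $2$-current $S$ of finite mass with the following properties. It is a limit in mass of integral polyhedral chains with even boundary, but $\partial(S-2I)\ne0$ for every integer rectifiable current $I$ of finite mass.
\end{corollary}

\begin{proof}
By Proposition~\ref{P.poly} and dilation, there are integral polyhedral chains $S_j,T_j$ in $\R^{N_j}$ with $\partial S_j=2T_j$, $\M(S_j)=2^{-j}$ and $\calA(T_j)\ge j$. Write $\ell^2$ as the orthogonal sum of the spaces $\R^{N_j}$, and let $S=\sum_jS_j$. The orthogonal projection $\Pi_j$ onto $\R^{N_j}$ sends $S$ to $S_j$. If $\partial(S-2I)=0$, then $\Pi_{j\#}I$ is an integral current with boundary $T_j$. Hence $\M(I)\ge j$ for every $j$, which is impossible.
\end{proof}

\subsection{low dimensions and odd multiples}

The dimension at which our estimates first give $\calA(2\Gamma)<\calA(\Gamma)$ is extremely large. We do not know whether this inequality can hold in $\R^4$, or whether $\log\log N$ is the true rate of growth in \eqref{main}.

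Since $\calA(k\Gamma)\le\frac k2\calA(2\Gamma)$ for even $k$, Theorem~\ref{T.main} makes $\calA(k\Gamma)/\calA(\Gamma)$ arbitrarily small for each even $k$. It does not do so for odd $k$. For that one would replace $X$ by a complex in which $k$ sheets meet along a curve. The closed walks used to define $F_0$ would then have to branch, and we have no substitute for \eqref{trace} in that setting.

\end{document}
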